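\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Var}{\operatorname{Var}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
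\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A positive proportion of hypergeometric groups are thin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We introduce a notion of positivity for rational functions, and show that a hypergeometric group is a discrete free product whenever the quotient of its two defining polynomials is a product of at least two positive functions. This yields a criterion for thinness that can be read off from the exponents, in every degree. As an application, we prove that for all large $n$, a proportion bounded away from zero of the integral hypergeometric groups of degree $n$ are thin. The same holds among those with a maximally unipotent local monodromy.
\end{abstract}

\tableofcontents

\section{Introduction}

A subgroup of $\GL_n(\Z)$ is \emph{thin} if it has infinite index in the integer points of its Zariski closure, and \emph{arithmetic} otherwise. The monodromy groups of the hypergeometric equations ${}_nF_{n-1}$ have become the main testing ground for this dichotomy. Levelt gave explicit generators for them, and Beukers and Heckman \cite{BH} computed their Zariski closures, which in the integral case are usually symplectic or orthogonal groups. Sarnak \cite[Section 3.5]{Sar} asked which of them are thin, and pointed to the need for a certificate of thinness that applies as $n\to\infty$. Fuchs, Meiri and Sarnak \cite{FMS} asked which of the two behaviours is typical. Venkataramana \cite{Ven} records the common belief that most of these groups are thin, and the absence of a general criterion outside real rank one.

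On the arithmetic side, there is the criterion of Singh and Venkataramana \cite{SV}, and there are many infinite families; see \cite{Sah} for recent ones. On the thin side, \cite{FMS} gives infinite families in $\mathrm O(n-1,1)$, by a method that is special to rank one. In higher rank, Brav and Thomas \cite{BT} found seven thin groups in $\Sp_4$ by playing ping-pong with cones, and Filip and Fougeron \cite{FF} and Filip \cite{Fil} placed these in families of discrete groups of degree four. Bajpai, Dona and Nitsche \cite{BDN}, Singh and Singh \cite{SS}, and Bajpai and Nitsche \cite{BN} treated degrees up to six one group at a time, mostly by computer; see also \cite{RTTW}. As far as we know, the literature contains no thin example of higher rank with Zariski closure $\Sp_n$ or $\mathrm O_n$ and $n>6$.

The goal of this paper is to give a certificate that is valid in all degrees, see Theorem \ref{thm: main intro}, and to prove that it applies to a positive proportion of all integral hypergeometric groups, see Theorem \ref{thm: count intro}. In particular, it is false that almost all hypergeometric groups are arithmetic.

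Our use of positivity is loosely inspired by Kim, Tan and Zhang \cite{KTZ}. They place a domain defined by positivity at each vertex of a directed graph, and show that the nesting of these domains along edges forces growth along all directed paths. (They attribute this use of graphs to Bochi, Potrie and Sambarino \cite{BPS}.) Unlike classical ping-pong, their method needs no large eigenvalue gaps, and it applies to representations that are not discrete. Our argument shares both features. All eigenvalues of our generators have modulus one, and our groups are assembled from pieces that are in general not discrete. The positivity of flags used in \cite{KTZ} will be replaced by the positivity of a single matrix coefficient.

\subsection{A criterion for thinness}

A \emph{hypergeometric pair} of degree $n$ is a pair of coprime real polynomials
\[f(x)=\prod_{j=1}^n(x-e^{2\pi i\alpha_j}),\qquad g(x)=\prod_{j=1}^n(x-e^{2\pi i\beta_j}),\qquad \alpha_j,\beta_j\in\R/\Z.\]
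It is \emph{integral} if $f,g\in\Z[x]$, that is, if both are products of cyclotomic polynomials. Let $A$ and $B$ be the companion matrices of $f$ and $g$, and let $T:=A^{-1}B$. The \emph{hypergeometric group} of the pair is
\[\Gamma(f,g):=\langle A,B\rangle=\langle A,T\rangle\subset\GL_n(\R).\]
Write $\|\alpha\|$ for the distance from $\alpha$ to $\Z$. The \emph{zigzag function} of the pair is
\[Z(\theta):=\#\{j:\|\alpha_j\|<\theta\}-\#\{j:\|\beta_j\|<\theta\},\qquad 0<\theta\le\tfrac12.\]
It is a symmetrized form of the diagram that computes Hodge numbers in the work of Corti and Golyshev \cite{CG} and Fedorov \cite{Fed}.

\begin{theorem}[Theorem \ref{thm: main}]\label{thm: main intro}
Let $(f,g)$ be a hypergeometric pair of degree $n$ that satisfies one of the following conditions.
\begin{enumerate}
\item[(Z1)] $\min Z\ge2$ and $\max Z\le3\min Z$.
\item[(Z2)] There are integers $a,b$ and a real number $\Delta\ge0$ such that $\min\{a,b\}\ge2\Delta+2$ and $|Z(\theta)-a(1-2\theta)-2b\theta|\le\Delta$ for all $\theta$.
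\end{enumerate}
Then $\Gamma(f,g)$ is discrete and equals $\langle A\rangle*\langle T\rangle$. It is isomorphic to $\Z*\Z$ if $n$ is even, and to $\Z*\Z/2$ if $n$ is odd. If moreover $(f,g)$ is integral and $n\ge4$, then $\Gamma(f,g)$ is thin, and its Zariski closure is $\Sp_n$ or $\mathrm O_n$ respectively.
\end{theorem}

In (Z2), one may take for $a$ the multiplicity of $1$ as a root of $f$, and for $b$ the multiplicity of $-1$ as a root of $g$. The condition then asks that these two multiplicities be large compared with the discrepancy of the remaining exponents. In (Z1), the bound $3\min Z$ is optimal for real exponents, for every value of $\min Z$; see Proposition \ref{prop: sharp}.

\subsection{Application to the density of thin groups}

Let $\Hc_n$ be the finite set of integral hypergeometric pairs of degree $n$, and let $\Uc_n\subset\Hc_n$ consist of the pairs with $f=(x-1)^n$. The logarithms of $|\Hc_n|$ and $|\Uc_n|$ both have order $\sqrt n$, see \cite{BM}.

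\begin{theorem}[Theorem \ref{thm: count}]\label{thm: count intro}
There is a constant $c>0$ such that for all sufficiently large $n$, the group $\Gamma(f,g)$ is thin for at least $c\,|\Hc_n|$ of the pairs in $\Hc_n$, and for at least $c\,|\Uc_n|$ of the pairs in $\Uc_n$. These groups are Zariski dense in $\Sp_n$ if $n$ is even, and in $\mathrm O_n$ if $n$ is odd.
\end{theorem}

We do not compute $c$. We also do not prove that the proportion of thin groups tends to one, and we leave this stronger statement open.

Section \ref{sec: examples} contains explicit families. For instance, we prove thinness for the groups attached to all Calabi--Yau complete intersections of dimension at least three that are cut out of projective space by two or more hypersurfaces of even degree.

\subsection{Proof of Theorem \ref{thm: main intro}}

A \emph{block} is a triple $(W,U,v)$, where $W$ is a finite-dimensional real vector space with a possibly degenerate symmetric bilinear form, $U\in\GL(W)$ is an isometry, and $v\in W$ satisfies $\langle v,v\rangle=2$. The map
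\[S(y):=\langle y,v\rangle v-y\]
is then an isometric involution that fixes $v$.

\begin{definition}\label{def: positive}
The block $(W,U,v)$ is \emph{positive} if $\langle hv,v\rangle\ge2$ for all $h$ in the group generated by $U$ and $S$. A rational function is \emph{positive} if its Taylor series is $1+\sum_{k\ge1}\langle U^kv,v\rangle x^k$ for some positive block.
\end{definition}

To a hypergeometric pair we associate the rational function
\[G_{f,g}(x):=\frac{\det(1-xB)}{\det(1-xA)}=\pm\frac{g(x)}{f(x)}.\]
The proof of Theorem \ref{thm: main intro} rests on two results. The first one turns a factorization of $G_{f,g}$ into a system of nested domains.

\begin{theorem}[Theorem \ref{thm: product}]\label{thm: product intro}
If $G_{f,g}$ is a product of $m\ge2$ positive functions, then $\Gamma(f,g)$ is discrete and equals $\langle A\rangle*\langle T\rangle$.
\end{theorem}

The factors need not have rational coefficients, and their zeros and poles may cancel. This freedom is what makes the second result sufficient.

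\begin{theorem}[Theorem \ref{thm: families}]\label{thm: families intro}
The function $G_{f,g}$ is positive whenever $Z$ takes values in $\{1,3\}$. For every $N\ge1$, the functions $(1+x)^N/(1-x^N)$ and $(1-(-x)^N)/(1-x)^N$ are positive.
\end{theorem}

Zigzag functions add when rational functions are multiplied. Under (Z1) or (Z2), we cut the graph of $Z$ into layers, each of which comes from Theorem \ref{thm: families intro}.

\subsection{Organization of paper}
Sections \ref{sec: product} and \ref{sec: families} are devoted to Theorems \ref{thm: product intro} and \ref{thm: families intro}. We combine them in Section \ref{sec: thin} to obtain Theorem \ref{thm: main intro}. Section \ref{sec: count} contains the proof of Theorem \ref{thm: count intro}, followed by the examples.

\section{Products of positive functions}\label{sec: product}

This section proves Theorem \ref{thm: product intro}, in the more precise form of Theorem \ref{thm: product}. In Section \ref{sec: transfer}, we explain why $\Gamma(f,g)$ may be replaced by any model with the same rational function. We build such a model in Section \ref{sec: cascade}, and equip it with domains in Section \ref{sec: domains}.

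\subsection{Transfer functions}\label{sec: transfer}

A \emph{system} $(V,A,u,t)$ consists of a finite-dimensional real vector space $V$, an element $A\in\GL(V)$, a vector $u\in V$, and a linear form $t\in V^*$. Write $u\otimes t$ for the map $y\mapsto t(y)u$, and set
\[T:=1-u\otimes t,\qquad c_k:=t(A^ku)\quad(k\in\Z).\]
The \emph{transfer function} of the system is
\[G(x):=\frac{\det(1-xAT)}{\det(1-xA)}=1+x\,t\big((1-xA)^{-1}Au\big).\]
Its expansions at $0$ and at $\infty$ are
\begin{equation}\label{eqn: expansions}
G(x)=1+\sum_{k\ge1}c_kx^k\qquad\text{and}\qquad G(x)=1-\sum_{k\ge0}c_{-k}x^{-k}.
\end{equation}
Hence $G$ determines every $c_k$. Multiplying out a product gives the following.

\begin{observation}\label{obs: universal}
If $\gamma$ is a given product of factors of the form $A^{\pm1}$ and $1-k\,u\otimes t$, then the number $t(\gamma u)$ depends only on the transfer function of the system.
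\end{observation}

The companion matrices of a hypergeometric pair differ by a matrix of rank one, so the pair defines a system with $T=A^{-1}B$ and transfer function $G_{f,g}$. A block $(W,U,v)$ defines the system $(W,U,v,\langle\cdot,v\rangle)$. Here $T=-S$, and the transfer function is the series in Definition \ref{def: positive}.

\begin{theorem}\label{thm: product}
Let $(f,g)$ be a hypergeometric pair such that $G_{f,g}$ is a product of $m\ge2$ positive functions. Then $\Gamma(f,g)$ is discrete and equals $\langle A\rangle*\langle T\rangle$. The element $A$ has infinite order, $\det T=(-1)^m$, and the order of $T$ is infinite for even $m$ and two for odd $m$.
\end{theorem}

\subsection{Connecting blocks in series}\label{sec: cascade}

The construction below is the series connection of linear systems, see \cite{BGK}. It plays the role that multiplicative convolution plays in Katz's treatment of hypergeometric equations \cite{Kat}.

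Let $(W_i,U_i,v_i)$, $i=1,\dots,m$, be positive blocks, with involutions $S_i$ and transfer functions $G_i$. Let $V:=\bigoplus W_i$ and $v:=(v_1,\dots,v_m)$. For $y=(y_1,\dots,y_m)\in V$, let $t_i(y):=\langle y_i,v_i\rangle$. Set $t:=t_1+\dots+t_m$ and $P:=v\otimes t$, and define endomorphisms $D,J,L,L'$ of $V$ by
\begin{align*}
(Dy)_i&=U_iy_i,&(Ly)_i&=y_i+\sum_{j<i}t_j(y)\,v_i,\\
(Jy)_i&=(-1)^{i-1}y_i,&(L'y)_i&=S_iy_i+\sum_{j>i}t_j(y)\,v_i.
\end{align*}
Note that $D$ commutes with $J$, and that $L+L'=P$.

\begin{lemma}\label{lem: identities}
We have $LJv=v$, $\ t\circ JL=(-1)^{m-1}t$, and $LJL=J$.
\end{lemma}

\begin{proof}
The first identity holds because $(-1)^{i-1}+2\sum_{j<i}(-1)^{j-1}=1$. For the other two, fix $y\in V$, and put $z:=JLy$ and $\sigma_i:=\sum_{j\le i}t_j(y)$. Then
\[z_i=(-1)^{i-1}(y_i+\sigma_{i-1}v_i)\qquad\text{and}\qquad t_i(z)=(-1)^{i-1}(\sigma_i+\sigma_{i-1}).\]
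Summing gives $\sum_{j\le i}t_j(z)=(-1)^{i-1}\sigma_i$. The case $i=m$ is the second identity. Finally, $(Lz)_i=z_i+(-1)^{i}\sigma_{i-1}v_i=(-1)^{i-1}y_i$.
\end{proof}

\begin{lemma}\label{lem: cascade}
The system $(V,DL,Jv,t)$ has transfer function $G_1\cdots G_m$, and it satisfies $c_0=1-(-1)^m$.
\end{lemma}

\begin{proof}
The map $DL$ is block lower triangular with diagonal blocks $U_i$. By Lemma \ref{lem: identities},
\[DL(1-Jv\otimes t)=D(L-P)=-DL',\]
which is block upper triangular with diagonal blocks $-U_iS_i$. Taking determinants gives the first claim. Also, $t(Jv)=2\sum_i(-1)^{i-1}=1-(-1)^m$.
\end{proof}

\subsection{Forward domains}\label{sec: domains}

Let $H_i$ be the group generated by $U_i$ and $S_i$, and define
\[\nu_i(w):=\inf_{h\in H_i}\langle hw,v_i\rangle\in[-\infty,\infty),\qquad w\in W_i.\]
The function $\nu_i$ is $H_i$-invariant, and $\nu_i(w)\le\langle w,v_i\rangle$. Since the block is positive, $\nu_i(v_i)=2$ and
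\begin{equation}\label{eqn: superadditive}
\nu_i(hw+sv_i)\ge\nu_i(w)+2s\qquad\text{for all }h\in H_i\text{ and }s\ge0.
\end{equation}
Define a domain and a height function on it by
\[\Omega:=\{y\in V:\nu_i(y_i)\ge2\text{ for all }i\},\qquad\hgt(y):=\sum_{i=1}^m\nu_i(y_i).\]
Then $v\in\Omega$, and $D^{\pm1}$ preserves both $\Omega$ and $\hgt$. On $\Omega$ we have $t_i\ge2$ and $t\ge\hgt$.

\begin{lemma}\label{lem: nesting}
Suppose that $m\ge2$. Let $Y=L+kP$ with $k\in\Z$, or $Y=J+kP$ with $k\in\Z\setminus\{0\}$. Then one of the maps $\pm Y$ sends $\Omega$ into $\Omega$ and increases $\hgt$ by at least $\max\{1,|k|\}$.
\end{lemma}

\begin{proof}
Since $L-P=-L'$, one of $\pm Y$ has the form
\[L+lP,\qquad L'+lP,\qquad\text{or}\qquad(l+1)P\pm J,\]
where $l\ge0$ and $l+1\ge\max\{1,|k|\}$. Let $y\in\Omega$. In each case, the $i$-th component of the image of $y$ is $h_iy_i+s_iv_i$ with $h_i\in\{1,S_i\}$. In the first case $s_i=lt(y)+\sum_{j<i}t_j(y)$, and in the second case $s_i=lt(y)+\sum_{j>i}t_j(y)$. In the third case, $s_i$ is either $(l+1)t(y)$ or $lt(y)+\sum_{j\ne i}t_j(y)$, because $-y_i=S_iy_i-t_i(y)v_i$.

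Thus every $s_i$ is non-negative. Since $m\ge2$, some $s_i$ is at least $2(l+1)$. Now apply \eqref{eqn: superadditive}.
\end{proof}

\subsection{Proof of Theorem \ref{thm: product}}

Let $\Pi:=\langle\mathsf a\rangle*\langle\mathsf t\rangle$, where $\mathsf a$ has infinite order, and $\mathsf t$ has infinite order for even $m$ and order two for odd $m$. Every $\gamma\in\Pi$ has a normal form
\begin{equation}\label{eqn: normal form}
\gamma=\mathsf t^{k_r}\mathsf a^{e_r}\mathsf t^{k_{r-1}}\cdots\mathsf t^{k_1}\mathsf a^{e_1}\mathsf t^{k_0},\qquad e_i=\pm1,
\end{equation}
in which $k_i\ne0$ whenever $0<i<r$ and $e_i\ne e_{i+1}$. Here $k_i\in\Z$ for even $m$, and $k_i\in\{0,1\}$ for odd $m$. We think of \eqref{eqn: normal form} as a directed path $e_1,\dots,e_r$ in a graph with the two vertices $\pm1$, whose edges are labelled by the exponents $k_i$.

Consider any system with transfer function $G_1\cdots G_m$. By Lemma \ref{lem: cascade} and \eqref{eqn: expansions}, it has $c_0=1-(-1)^m$. Hence $\det T=(-1)^m$, we have $T^2=1$ for odd $m$, and $T^k=1-k\,u\otimes t$ for all allowed exponents $k$. In particular, $\mathsf a\mapsto A$ and $\mathsf t\mapsto T$ define a representation $\rho$ of $\Pi$.

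\begin{proposition}\label{prop: growth}
Suppose that $m\ge2$. If $r\ge1$ and $k_0=k_r=0$ in \eqref{eqn: normal form}, then
\[|t(\rho(\gamma)u)|\ge\sum_{0<i<r}\max\{1,|k_i|\}.\]
\end{proposition}

\begin{proof}
By Observation \ref{obs: universal}, we may work in the system of Lemma \ref{lem: cascade}, where $A=DL$ and $u=Jv$. Lemma \ref{lem: identities} gives $L^{-1}=JLJ$, so $A^e=O_eD^eI_e$ for $e=\pm1$, where
\[O_{1}:=1,\qquad I_{1}:=L,\qquad O_{-1}:=JL,\qquad I_{-1}:=J.\]
By the same lemma, for both values of $e$ we have
\[I_eu=v,\qquad t\circ O_e=\pm t,\qquad I_eO_e=L,\qquad I_{-e}O_e=J.\]
Therefore
\[t(\rho(\gamma)u)=\pm t\big(D^{e_r}Y_{r-1}D^{e_{r-1}}\cdots Y_1D^{e_1}v\big),\]
where
\[Y_i:=I_{e_{i+1}}(1-k_i\,u\otimes t)O_{e_i}=\begin{cases}L\pm k_iP&\text{if }e_{i+1}=e_i,\\ J\pm k_iP&\text{if }e_{i+1}\ne e_i.\end{cases}\]
Lemma \ref{lem: nesting} applies to every $Y_i$. So up to sign, the vector in parentheses lies in $\Omega$ and has height at least $\sum_{0<i<r}\max\{1,|k_i|\}$. It remains to recall that $t\ge\hgt$ on $\Omega$.
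\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: product}]
Let $\rho:\Pi\to\Gamma(f,g)$ be the representation given by the system of $(f,g)$. For $\gamma$ as in \eqref{eqn: normal form}, set $\gamma':=\mathsf a^{e_r}\gamma\,\mathsf a^{e_1}$ if $r\ge1$, and $\gamma':=\mathsf a\gamma\mathsf a$ if $r=0$. This is again a normal form, so Proposition \ref{prop: growth} gives
\[\sum_{i=0}^r\max\{1,|k_i|\}\le|t(\rho(\gamma')u)|\le C\|\rho(\gamma)\|,\]
with $C$ independent of $\gamma$. Thus only finitely many elements of $\Pi$ are sent into any bounded set of matrices. Hence $\rho$ has discrete image and finite kernel. A non-trivial free product has no non-trivial finite normal subgroup, so $\rho$ is injective.
\end{proof}

\section{Two families of positive functions}\label{sec: families}

Here we prove Theorem \ref{thm: families intro}, restated as Theorem \ref{thm: families}. The first family comes from hyperbolic geometry, and the second from Pascal's triangle.

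\subsection{Zigzag functions}

Let $\Rc$ be the multiplicative group of real rational functions $G$ such that $G(0)=1$ and all zeros and poles of $G$ on the Riemann sphere lie on the unit circle. For $G\in\Rc$ and $0<\theta\le\frac12$, let $Z_G(\theta)$ be the number of poles minus the number of zeros of $G$ in the open arc $\{e^{2\pi i\alpha}:|\alpha|<\theta\}$, counted with multiplicity. For $G=G_{f,g}$, this is the zigzag function of $(f,g)$.

\begin{observation}\label{obs: zigzag}
The function $Z_G$ is a left-continuous step function of constant parity. The map $G\mapsto Z_G$ is an injective homomorphism.
\end{observation}

Indeed, non-real zeros and poles come in conjugate pairs. So $Z_G$ has even jumps, and it determines the order of $G$ at every point other than $-1$. The order at $-1$ is then determined too, because the orders sum to zero.

\begin{theorem}\label{thm: families}
\begin{enumerate}
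\item Every left-continuous step function $(0,\frac12]\to\{1,3\}$ equals $Z_G$ for a positive function $G\in\Rc$.
\item For every $N\ge1$, the functions
\[F_N(x):=\frac{(1+x)^N}{1-x^N}\qquad\text{and}\qquad F_N^*(x):=\frac{1}{F_N(-x)}=\frac{1-(-x)^N}{(1-x)^N}\]
are positive.
\end{enumerate}
\end{theorem}

Of $N$ equally spaced points on the circle, the arc $|\alpha|<\theta$ contains a number within $1$ of $2N\theta$. Hence
\begin{equation}\label{eqn: Pascal zigzag}
|Z_{F_N}(\theta)-2N\theta|\le1\qquad\text{and}\qquad|Z_{F_N^*}(\theta)-N(1-2\theta)|\le1.
\end{equation}
Both zigzag functions are at least $1$, because the arc contains $1$ and omits $-1$.

\subsection{Proof of Theorem \ref{thm: families}(1)}

The blocks in this case are Lorentzian, and $S$ acts on hyperbolic space as the symmetry about a point. In the integral case, these are the groups studied in \cite{FMS}.

Write the set where the step function equals $3$ as a union of intervals $(\theta_j,\theta_j']$, $j=1,\dots,l$, with disjoint closures. Put $\omega_j:=e^{2\pi i\theta_j}$, $\xi_j:=2\cos2\pi\theta_j$ and $\xi_j':=2\cos2\pi\theta_j'$. The step function is then $Z_G$ for
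\[G(x):=\frac{1+x}{1-x}\prod_{j=1}^l\frac{1-\xi_j'x+x^2}{1-\xi_jx+x^2}.\]
Since the intervals $[\xi_j',\xi_j]$ are disjoint,
\[\prod_{j=1}^l\frac{s-\xi_j'}{s-\xi_j}=1+\sum_{j=1}^l\frac{r_j}{s-\xi_j},\qquad\text{where}\quad r_j=(\xi_j-\xi_j')\prod_{i\ne j}\frac{\xi_j-\xi_i'}{\xi_j-\xi_i}>0.\]
Substitute $s=x+x^{-1}$, and use the identity
\[\frac{1+x}{1-x}\cdot\frac{x}{1-\xi_jx+x^2}=\sum_{k\ge1}|1+\omega_j+\dots+\omega_j^{k-1}|^2x^k.\]
This shows that for $k\ge1$, the $k$-th Taylor coefficient of $G$ is
\begin{equation}\label{eqn: Lorentz coefficients}
2+\sum_{j=1}^lr_j|1+\omega_j+\dots+\omega_j^{k-1}|^2.
\end{equation}

Equip $W:=\R\oplus\C^l\oplus\R$ with the form
\[\langle(p,z,q),(p',z',q')\rangle:=pq'+p'q-2\operatorname{Re}(z\cdot\bar z'),\]
which has signature $(1,2l+1)$. The vectors $v(z):=(1,z,1+|z|^2)$ satisfy
\[\langle v(z),v(z')\rangle=2+|z-z'|^2.\]
Let $\omega:=\mathrm{diag}(\omega_1,\dots,\omega_l)$ and $w:=(\sqrt{r_1},\dots,\sqrt{r_l})$. The map
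\[U(p,z,q):=\big(p,\ \omega z+pw,\ q+2\operatorname{Re}(\omega z\cdot\bar w)+p|w|^2\big)\]
is an isometry with $Uv(z)=v(\omega z+w)$. So for $v:=v(0)$, the number $\langle U^kv,v\rangle$ equals \eqref{eqn: Lorentz coefficients}, and the block $(W,U,v)$ has transfer function $G$.

Both $U$ and $S$ preserve the sheet of the hyperboloid $\langle y,y\rangle=2$ that contains $v$. By the reverse Cauchy--Schwarz inequality, any two points of this sheet have product at least $2$. Hence the block is positive.\qed

\subsection{Proof of Theorem \ref{thm: families}(2)}

If $(W,U,v)$ is a positive block with transfer function $G$, then $(W,US,v)$ is positive too, since it defines the same group. Its transfer function is
\[\frac{\det(1+xU)}{\det(1-xUS)}=\frac1{G(-x)}.\]
It therefore suffices to treat $F_N$. The function $F_1=F_2=(1+x)/(1-x)$ is covered by part (1), so assume that $N\ge3$.

Let $W$ be the space of $N$-periodic real sequences $\lambda=(\lambda_k)_{k\in\Z}$, and let $v_k\in W$ be the indicator function of $k+N\Z$. For integers $p\le q$, define the \emph{bracket}
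\[\lambda[p,q]:=\sum_{k=p}^q\binom{q-p}{k-p}\lambda_k.\]
For $p<q$, Pascal's rule gives
\begin{equation}\label{eqn: Pascal}
\lambda[p,q]=\lambda[p,q-1]+\lambda[p+1,q].
\end{equation}
Define a bilinear form on $W$ by $\langle\lambda,v_k\rangle:=\lambda[k,k+N]$. Then $\langle v_k,v_k\rangle=2$, and $\langle v_j,v_k\rangle=\binom N{j-k}$ for $0<j-k<N$, so the form is symmetric. Let $U$ be the shift $v_k\mapsto v_{k+1}$. The block $(W,U,v_0)$ has transfer function $F_N$.

Let $S_k(\lambda):=\langle\lambda,v_k\rangle v_k-\lambda$. We now place a domain at each vertex of the complete graph on $\Z/N$. Let $\Omega_j$ be the set of $\lambda\in W$ such that $\lambda[j-1,j+1]\ge2$ and
\begin{enumerate}
\item[(i)] $\lambda[j-i,j]\ge0$ and $\lambda[j,j+i]\ge0$ for $1\le i\le N-1$,
\item[(ii)] $|\lambda[p,q]|\le\lambda[j-1,j+1]$ for $j<p<q<j+N$,
\item[(iii)] $|\lambda[p,p+1]|\le\min\{\lambda[j-1,j],\lambda[j,j+1]\}$ for $j<p<j+N-1$.
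\end{enumerate}
This set depends only on $j$ modulo $N$, and it contains $v_j$.

\begin{lemma}\label{lem: Pascal}
If $\lambda\in\Omega_j$ and $k\not\equiv j\pmod N$, then $\langle\lambda,v_k\rangle\ge2$ and $S_k\lambda\in\Omega_k$.
\end{lemma}

\begin{proof}
We may assume that $k<j<k+N$. Let $\tau:=\lambda[k,k+N]=\langle\lambda,v_k\rangle$.

Consider first the brackets $\lambda[p,q]$ with $k\le p\le j\le q\le k+N$ and $p<q$. Those with $p=j$ or $q=j$ are non-negative by (i). If $p<j<q$, then \eqref{eqn: Pascal} expresses $\lambda[p,q]$ as a sum of two shorter brackets of the same kind. By induction, all of these brackets are non-negative. Each of them occurs when $\tau$ is expanded repeatedly in this way, so each is at most $\tau$. In particular, $\tau\ge\lambda[j-1,j+1]\ge2$.

The brackets over subintervals of $[k,k+N]$ that miss $j$ are controlled by (ii) and periodicity. We conclude that
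\begin{equation}\label{eqn: apex}
|\lambda[p,q]|\le\tau\qquad\text{for all }k\le p<q\le k+N.
\end{equation}
Furthermore, (iii) implies that whenever $p\not\equiv q\pmod N$,
\begin{equation}\label{eqn: two edges}
|\lambda[p,p+1]|+|\lambda[q,q+1]|\le\lambda[j-1,j]+\lambda[j,j+1]=\lambda[j-1,j+1]\le\tau.
\end{equation}

Let $\lambda':=S_k\lambda=\tau v_k-\lambda$. For $1\le i\le N-1$, we have
\[\lambda'[k,k+i]=\tau-\lambda[k,k+i],\qquad\lambda'[k-i,k]=\tau-\lambda[k+N-i,k+N].\]
So \eqref{eqn: apex} gives (i) for $\lambda'$ at $k$. By \eqref{eqn: two edges},
\[\lambda'[k-1,k+1]=2\tau-\lambda[k-1,k]-\lambda[k,k+1]\ge\tau\ge2.\]
For $k<p<q<k+N$ we have $\lambda'[p,q]=-\lambda[p,q]$, so (ii) follows from \eqref{eqn: apex}. Finally, if $k<p<k+N-1$, then \eqref{eqn: two edges} shows that $|\lambda[p,p+1]|$ is at most both $\tau-\lambda[k-1,k]$ and $\tau-\lambda[k,k+1]$. This is (iii).
\end{proof}

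We have $US_kU^{-1}=S_{k+1}$, $S_k^2=1$ and $S_kv_k=v_k$. Hence every vector in the orbit of $v_0$ under $\langle U,S_0\rangle$ has the form $\lambda=S_{k_r}\cdots S_{k_1}v_{k_0}$, where consecutive indices are distinct modulo $N$. We must show that $\langle\lambda,v_0\rangle\ge2$. If $r\ge1$ and $k_r\equiv0$, then removing $S_{k_r}$ does not change this product. So we may assume that $\lambda=v_0$ or $k_r\not\equiv0$. In the first case the product is $2$. In the second case, Lemma \ref{lem: Pascal} shows by induction that $\lambda\in\Omega_{k_r}$, and then that $\langle\lambda,v_0\rangle\ge2$.\qed

\section{Thin hypergeometric groups}\label{sec: thin}

We can now prove Theorem \ref{thm: main intro}. We recall the statement.

\begin{theorem}\label{thm: main}
If a hypergeometric pair $(f,g)$ of degree $n$ satisfies (Z1) or (Z2), then $\Gamma(f,g)$ is discrete and equals $\langle A\rangle*\langle T\rangle$. It is isomorphic to $\Z*\Z$ if $n$ is even, and to $\Z*\Z/2$ if $n$ is odd. If moreover $(f,g)$ is integral and $n\ge4$, then $\Gamma(f,g)$ is thin, and its Zariski closure is $\Sp_n$ or $\mathrm O_n$ respectively.
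\end{theorem}

\subsection{Cutting the zigzag into layers}

\begin{lemma}\label{lem: layers}
Let $G\in\Rc$ and $m:=\min Z_G$. If $m\ge1$ and $\max Z_G\le3m$, then $G$ is a product of $m$ positive functions.
\end{lemma}

\begin{proof}
By parity, $Z_G$ takes values in $\{m,m+2,\dots,3m\}$. For $i=1,\dots,m$, let $Z_i$ equal $3$ where $Z_G\ge m+2i$, and $1$ elsewhere. Then $Z_G=Z_1+\dots+Z_m$. Apply Theorem \ref{thm: families}(1) and Observation \ref{obs: zigzag}.
\end{proof}

\begin{proposition}\label{prop: factor}
If $(f,g)$ satisfies (Z1) or (Z2), then $Z\ge2$, and $G_{f,g}$ is a product of at least two positive functions.
\end{proposition}

\begin{proof}
Under (Z1), this is Lemma \ref{lem: layers}. Assume (Z2), and let $s:=\min\{a,b\}$. Then $Z\ge s-\Delta\ge2$. If $a=b$, then (Z1) holds, since $s+\Delta\le3(s-\Delta)$.

Otherwise, let $F:=F^*_{a-b}$ if $a>b$, and $F:=F_{b-a}$ if $a<b$. By \eqref{eqn: Pascal zigzag}, the function $G:=G_{f,g}/F\in\Rc$ satisfies
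\[|Z_G-s|\le\Delta+1\le s/2.\]
Thus $\min Z_G\ge s/2\ge1$ and $\max Z_G\le3s/2$, so Lemma \ref{lem: layers} applies to $G$. The factor $F$ is positive by Theorem \ref{thm: families}(2).
\end{proof}

\subsection{The Zariski closure}

A subgroup of $\GL_n(\C)$ is \emph{primitive} if it permutes the summands of no decomposition of $\C^n$ into two or more non-zero subspaces. We use the following results of Beukers and Heckman; see \cite[Section 2.1]{FMS} for the integral formulation.

\begin{theorem}[{\cite[Proposition 3.3 and Theorem 6.5]{BH}}]\label{thm: BH}
Let $(f,g)$ be an integral hypergeometric pair. Then $\Gamma(f,g)$ acts irreducibly on $\C^n$. Suppose that it is primitive and not virtually abelian. Then its Zariski closure is the isometry group of a non-degenerate rational bilinear form, which is alternating if $\det T=1$ and symmetric if $\det T=-1$.
\end{theorem}

\begin{proposition}\label{prop: thin}
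Let $(f,g)$ be a hypergeometric pair of degree $n$ with $Z>0$.
\begin{enumerate}
\item $\det T=(-1)^n$.
\item Suppose that $(f,g)$ is integral, that $n\ge4$, and that $\Gamma(f,g)$ is isomorphic to $\Z*\Z$ or $\Z*\Z/2$. Then $\Gamma(f,g)$ is thin, and its Zariski closure is $\Sp_n$ for even $n$ and $\mathrm O_n$ for odd $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Proof of (1). Since $Z$ is positive near $0$ and at $\frac12$, we have $f(1)=0=g(-1)$. By coprimality, $f(-1)\ne0\ne g(1)$. So $\det A=1$ and $\det B=(-1)^n$.

Proof of (2). Suppose that the group permutes the summands of $\C^n=V_1\oplus\dots\oplus V_k$, where $k\ge2$. It does so transitively, by irreducibility. If $TV_i\ne V_i$ for some $i$, then the rank one map $T-1$ is injective on $V_i$. All summands are then lines, so the group is virtually abelian, which is false.

Hence $T$ preserves every summand, and $A$ and $B$ both permute the summands by a $k$-cycle. So $f,g\in\R[x^k]$. It follows that $f$ and $g$ have the same number of roots in any half-open arc of angle $2\pi/k$. At $\theta=1/(2k)$, this says that the value of $Z$ and its right limit sum to zero, which contradicts $Z>0$. The group is therefore primitive, and Theorem \ref{thm: BH} identifies its Zariski closure $\mathbf H$.

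If $n$ is odd, then $n\ge5$, and the invariant form is indefinite because $\mathbf H(\Z)$ is infinite. By Meyer's theorem it is isotropic over $\Q$. So for both parities, $\mathbf H$ has an abelian unipotent $\Q$-subgroup of dimension at least two: take the unipotent radical of the stabilizer of a rational isotropic line if $n$ is odd, and of a rational Lagrangian if $n$ is even. Thus every finite index subgroup of $\mathbf H(\Z)$ contains $\Z^2$. The virtually free group $\Gamma(f,g)$ does not.
\end{proof}

\subsection{Proof of Theorem \ref{thm: main}}

By Proposition \ref{prop: factor}, Theorem \ref{thm: product} applies for some $m\ge2$. By Proposition \ref{prop: thin}(1), $(-1)^m=\det T=(-1)^n$, which gives the isomorphism type. The last claim is Proposition \ref{prop: thin}(2).\qed

\section{Applications to the density of thin groups}\label{sec: count}

In view of Theorem \ref{thm: main}, the following result implies Theorem \ref{thm: count intro}.

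\begin{theorem}\label{thm: count}
There is $c>0$ such that for all large $n$, condition (Z2) holds for at least $c\,|\Hc_n|$ pairs in $\Hc_n$, and for at least $c\,|\Uc_n|$ pairs in $\Uc_n$.
\end{theorem}

We set up a random model in Section \ref{sec: model}, estimate degrees and discrepancies in Sections \ref{sec: degrees} and \ref{sec: discrepancy}, and conclude in Section \ref{sec: count proof}.

\subsection{Random integral pairs}\label{sec: model}

Let $\Phi_d$ be the $d$-th cyclotomic polynomial, of degree $\varphi(d)$. An integral pair is determined by the integers $m_d$ such that $f/g=\prod_d\Phi_d^{m_d}$. For $0<\theta\le\frac12$, define
\[E_d(\theta):=\#\{k\in(\Z/d)^\times:\|k/d\|<\theta\}-2\theta\varphi(d).\]
The number of all $k\in\Z/d$ with $\|k/d\|<\theta$ is $2d\theta+\psi(d\theta)$, where $\psi(y):=2\lceil y\rceil-2y-1$ lies in $[-1,1]$. By M\"obius inversion,
\begin{equation}\label{eqn: Mobius}
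E_d(\theta)=\sum_{j\mid d}\mu(d/j)\psi(j\theta).
\end{equation}
So $|E_d|$ is at most the number of divisors of $d$. Since $\sum m_d\varphi(d)=0$, we have $Z=\sum m_dE_d$. Also, $E_1=1-2\theta$ and $E_2=-2\theta$. This gives the following.

\begin{observation}\label{obs: Z2}
Condition (Z2) holds if $\min\{m_1,-m_2\}\ge2\big\|\sum_{d\ge3}m_dE_d\big\|_\infty+2$.
\end{observation}

We use the conditioning device that Fristedt \cite{Fri} introduced for partitions. For $\eps>0$, let $q_d:=e^{-\eps\varphi(d)}$. Let $Y_d$ be independent random variables with $\Pb(Y_d=j)=(1-q_d)q_d^j$ for $j\ge0$. We consider two sequences $(X_d)_{d\ge1}$ of independent random variables.
\begin{itemize}
\item In \emph{model H}, $\Pb(X_d=j)=\frac{1-q_d}{1+q_d}\,q_d^{|j|}$ for all $j\in\Z$.
\item In \emph{model U}, $X_1=0$, and $X_d=-Y_d$ for $d\ge2$.
\end{itemize}
Almost surely, only finitely many $X_d$ are non-zero. Set
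\[N^\pm:=\sum_d\varphi(d)\max\{\pm X_d,0\}.\]
Let $\Ec$ be the event $\{N^+=N^-=n\}$ in model H, and the event $\{N^-=n\}$ in model U. All outcomes in $\Ec$ are equally likely. They correspond bijectively to $\Hc_n$ or $\Uc_n$ by setting $m_d=X_d$, except that $m_1=n$ in model U.

The mean $\Eb N^-$ decreases continuously from $\infty$ to $0$ as $\eps$ increases. We choose $\eps$ so that $\Eb N^-=n$. Then $\eps\to0$ as $n\to\infty$, and in model H we also have $\Eb N^+=n$. From now on $n$ is large, and implied constants do not depend on $n$.

It is classical that $\#\{d:\varphi(d)\le y\}=O(y)$, see \cite{Bat}. So the $k$-th smallest value of $\varphi$, counted with multiplicity, is at least a constant times $k$. Hence
\begin{equation}\label{eqn: totient sum}
\sum_dF(\eps\varphi(d))=O(\eps^{-1})
\end{equation}
for every fixed non-increasing integrable function $F\ge0$ on $(0,\infty)$. For $y>0$, we have $\Pb(\varphi(d)|X_d|\ge y)\le2e^{-\eps\max\{y,\varphi(d)\}}$, and likewise for $Y_d$. Therefore, for each fixed $r\ge1$,
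\begin{equation}\label{eqn: moments}
\Eb\big[(\varphi(d)|X_d|)^r\big]+\Eb\big[(\varphi(d)Y_d)^r\big]=O\big(\eps^{-r}e^{-\eps\varphi(d)/2}\big).
\end{equation}

\subsection{Distribution of the degrees}\label{sec: degrees}

Call a set $I$ of positive integers \emph{rich} if at least $1/(10\eps)$ of its elements are at most $1/\eps$. Write $\Sigma_I:=\sum_{d\in I}\varphi(d)Y_d$.

\begin{lemma}\label{lem: degrees}
The following hold uniformly over all rich sets $I$.
\begin{enumerate}
\item $\Pb(\Sigma_I=k)=O(\eps^{3/2}\min I)$ for all $k$.
\item For every $K'>0$ there is $M_0$ with the following property. If an interval has length at least $M_0/\eps$ and all its points are within $K'\eps^{-3/2}$ of $\Eb\Sigma_I$, then it contains $\Sigma_I$ with probability at least $\eps^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $d\le1/\eps$, we have $\Var(\varphi(d)Y_d)=\varphi(d)^2q_d/(1-q_d)^2\ge e^{-1}\eps^{-2}$. Together with \eqref{eqn: totient sum} and \eqref{eqn: moments}, this shows that $\Var\Sigma_I\asymp\eps^{-3}$, and that the third absolute central moments of the summands add up to $O(\eps^{-4})$. By the Berry--Esseen theorem for independent summands (see \cite{Pet}), the probability that $\Sigma_I$ lies in an interval differs by $O(\eps^{-4}\eps^{9/2})=O(\eps^{1/2})$ from the corresponding Gaussian probability.

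For an interval as in (2), the Gaussian probability is at least $c(K')M_0\eps^{1/2}$ with $c(K')>0$. This proves (2).

The same estimates hold for $\Sigma':=\Sigma_{I\setminus\{d\}}$, where $d:=\min I$. So $\Sigma'$ lies in any given interval of length $1/\eps$ with probability $O(\eps^{1/2})$. Since $\Pb(\varphi(d)Y_d=j)\le\eps d\,e^{-\eps j}$ for all $j\ge0$,
\[\Pb(\Sigma_I=k)\le\eps d\sum_{i\ge0}e^{-i}\,\Pb\big(i\le\eps(k-\Sigma')<i+1\big)=O(\eps^{3/2}d).\qedhere\]
\end{proof}

Let $Q$ be the power of two with $\eps^{-1/4}\le Q<2\eps^{-1/4}$. In model H, let $I^\pm:=\{d:\pm X_d>0\}$. Given these two sets, the variables $|X_d|-1$ for $d\in I^+\cup I^-$ are independent and distributed as $Y_d$. For either sign, each $d\le1/\eps$ lies in $I^\pm$ with probability $q_d/(1+q_d)>1/4$, independently. By Hoeffding's inequality,
\begin{equation}\label{eqn: rich}
\Pb\big(I^+\cap[Q,\infty)\text{ and }I^-\cap[Q,\infty)\text{ are rich}\big)=1-O(\eps^3).
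\end{equation}

\begin{lemma}\label{lem: upper}
$\Pb(\Ec)=O(\eps^3)$ in model H, and $\Pb(\Ec)=O(\eps^{3/2})$ in model U.
\end{lemma}

\begin{proof}
For model U, this is Lemma \ref{lem: degrees}(1). In model H, condition on $I^+$ and $I^-$. Then $N^+$ and $N^-$ are independent, and are distributed as translates of $\Sigma_{I^+}$ and $\Sigma_{I^-}$. Let $d^\pm:=\min(I^\pm\cup\{\lceil1/\eps\rceil\})$. By Lemma \ref{lem: degrees}(1) and \eqref{eqn: rich},
\[\Pb(\Ec)=O\big(\eps^3\,\Eb[d^+d^-]\big)+O(\eps^3).\]
The expectation is bounded, because $\Pb(d^\pm>k)\le(3/4)^k$ for all integers $k\ge0$.
\end{proof}

\subsection{Discrepancy of the exponents}\label{sec: discrepancy}

Write $\bar X_d:=X_d-\Eb X_d$, and set
\[\Delta_0:=\Big\|\sum_{d\ge3}(\Eb X_d)E_d\Big\|_\infty,\qquad\Delta_1:=\Big\|\sum_{3\le d<Q}\bar X_dE_d\Big\|_\infty,\qquad\Delta_2:=\Big\|\sum_{d\ge Q}\bar X_dE_d\Big\|_\infty.\]

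\begin{lemma}\label{lem: discrepancy}
There is a constant $K\ge1$ such that in both models,
\begin{enumerate}
\item $\Pb(\Delta_1>K/\eps)\le\frac14$ and $\Pb(\Delta_2>K/\eps)=O(\eps^3)$,
\item $\Delta_0\le K/\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (1). Let $\|\cdot\|_{40}$ denote the $L^{40}$ norm of a random variable. The divisor function and $d/\varphi(d)$ both grow more slowly than any positive power of $d$. So \eqref{eqn: moments} gives $\|\bar X_dE_d(\theta)\|_{40}=O(\eps^{-1}d^{-0.9})$, uniformly in $\theta$.

Let $B_j(\theta)$ be the sum of $\bar X_dE_d(\theta)$ over all $d\ge3$ with $2^j\le d<2^{j+1}$. For independent centred variables $\chi_d$, the Marcinkiewicz--Zygmund inequality gives $\|\sum\chi_d\|_{40}^2=O(\sum\|\chi_d\|_{40}^2)$. Hence
\[\|B_j(\theta)\|_{40}=O(\eps^{-1}2^{-0.4j}),\]
and the same bound holds for one-sided limits in $\theta$. The function $B_j$ is affine between consecutive fractions with denominator less than $2^{j+1}$. So $\sup|B_j|$ is the largest absolute value among its one-sided limits at $O(4^j)$ fixed points, and
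\[\big\|\sup|B_j|\big\|_{40}=O\big(4^{j/40}\eps^{-1}2^{-0.4j}\big)=O\big(\eps^{-1}2^{-0.35j}\big).\]
Summing over $j$ gives $\|\Delta_1\|_{40}=O(\eps^{-1})$ and $\|\Delta_2\|_{40}=O(\eps^{-1}Q^{-0.35})$. Both claims now follow from Markov's inequality, since $Q^{-14}\le\eps^3$.

Proof of (2). In model H we have $\Delta_0=0$. In model U we have $\Eb X_d=-w(d)$ for $d\ge2$, where $w(d):=1/(e^{\eps\varphi(d)}-1)$. Since $w(1)=w(2)\le1/\eps$, it suffices to bound $\sum_{d\ge1}w(d)E_d$. By \eqref{eqn: Mobius},
\[\sum_{d\ge1}w(d)E_d(\theta)=\sum_{j\ge1}\psi(j\theta)w^*(j),\qquad\text{where}\quad w^*(j):=\sum_{k\ge1}\mu(k)w(jk).\]
The Mellin transform of $1/(e^y-1)$ is $\Gamma(s)\zeta(s)$, where $\Gamma$ here denotes Euler's function. For $\operatorname{Re}s>1$, comparing Euler products gives
\[\zeta(s)\sum_{k\ge1}\mu(k)\varphi(jk)^{-s}=\varphi(j)^{-s}\Psi_j(s),\qquad\text{where}\quad\Psi_j(s):=\prod_{p\nmid j}\frac{1-(p-1)^{-s}}{1-p^{-s}}.\]
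Therefore
\[w^*(j)=\frac1{2\pi i}\int_{\operatorname{Re}s=2}\Gamma(s)\Psi_j(s)(\eps\varphi(j))^{-s}\,ds.\]
The product $\Psi_j$ converges locally uniformly for $\operatorname{Re}s>0$. For $\operatorname{Re}s\ge\frac12$, its factor at $p$ is $1+O(\min\{p^{-1/2},|s|p^{-3/2}\})$, so $|\Psi_j(s)|\le\exp(O(|s|^{1/2}))$ uniformly in $j$. Since $\Gamma(s)$ decays exponentially in vertical strips, we may also integrate along $\operatorname{Re}s=\frac12$. The two lines of integration give
\[w^*(j)=O\big(\min\{(\eps\varphi(j))^{-1/2},(\eps\varphi(j))^{-2}\}\big).\]
By \eqref{eqn: totient sum}, $\sum_j|w^*(j)|=O(\eps^{-1})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: count}}\label{sec: count proof}

We first arrange that the factors $\Phi_d$ with $d\ge3$ have small discrepancy and fall short of degree $n$ by a large multiple of $1/\eps$. We then fill the gap with $\Phi_1$ and $\Phi_2$. Let
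\[R^\pm:=\sum_{d\ge3}\varphi(d)\max\{\pm X_d,0\},\]
and let $K$ be the constant of Lemma \ref{lem: discrepancy}.

\medskip
{\bf Case 1: model H.} Let $\Fc$ be the $\sigma$-algebra generated by the $X_d$ with $3\le d<Q$ and by the sets $I^\pm\cap[Q,\infty)$. By \eqref{eqn: totient sum} and \eqref{eqn: moments},
\[\Eb R^\pm=n-O(\eps^{-1})\qquad\text{and}\qquad\Var\Eb[R^\pm\mid\Fc]\le\Var R^\pm=O(\eps^{-3}).\]
By Chebyshev's inequality, \eqref{eqn: rich} and Lemma \ref{lem: discrepancy}(1), there is a constant $K'$ for which the following $\Fc$-measurable event has probability at least $\frac12$:
\begin{itemize}
\item both sets $I^\pm\cap[Q,\infty)$ are rich,
\item $|\Eb[R^\pm\mid\Fc]-n|\le\frac12K'\eps^{-3/2}$ for both signs, and
\item $\Delta_1\le K/\eps$.
\end{itemize}
Let $M:=\max\{M_0,8K\}$, where $M_0$ is given by Lemma \ref{lem: degrees}(2). Given $\Fc$, the variables $R^+$ and $R^-$ are independent, and are distributed as translates of $\Sigma_{I^\pm\cap[Q,\infty)}$. For large $n$ we have $2M/\eps\le\frac12K'\eps^{-3/2}$. So on the event above, each of $R^\pm$ lies in $[n-2M/\eps,\,n-M/\eps]$ with conditional probability at least $\eps^{1/2}$.

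Now discard the event $\{\Delta_2>K/\eps\}$, which has probability $O(\eps^3)$. With probability at least $\eps/4$, we then have
\begin{equation}\label{eqn: good}
\frac M\eps\le n-R^\pm\le\frac{2M}\eps\qquad\text{and}\qquad\Big\|\sum_{d\ge3}X_dE_d\Big\|_\infty\le\frac{3K}\eps.
\end{equation}
The variables $X_1$ and $X_2$ are independent of each other and of the rest. Each of them takes any given integer value of modulus at most $2M/\eps$ with probability at least $\eps e^{-2M}/4$. So with probability at least $e^{-4M}\eps^3/64$, condition \eqref{eqn: good} holds together with
\[X_1=n-R^+\qquad\text{and}\qquad X_2=-(n-R^-).\]
Such an outcome lies in $\Ec$. It satisfies (Z2) by Observation \ref{obs: Z2}, because $M/\eps\ge6K/\eps+2$. Dividing by $\Pb(\Ec)=O(\eps^3)$ proves the claim for $\Hc_n$.

\medskip
{\bf Case 2: model U.} Let $\Fc$ be generated by the $X_d$ with $3\le d<Q$. Given $\Fc$, the variable $R^-$ is a translate of $\Sigma_I$ for the rich set $I=\{d:d\ge Q\}$. The argument of Case 1, with the minus sign only, shows that \eqref{eqn: good} holds for $R^-$ with probability at least $\eps^{1/2}/4$. So with probability at least $e^{-2M}\eps^{3/2}/16$, we have in addition $X_2=-(n-R^-)$.

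Such an outcome lies in $\Ec$, and its pair has $m_1=n\ge-m_2\ge M/\eps$. It therefore satisfies (Z2). Dividing by $\Pb(\Ec)=O(\eps^{3/2})$ proves the claim for $\Uc_n$.\qed

\subsection{Explicit examples}\label{sec: examples}

\subsubsection{Low degrees and stabilization}

Condition (Z1) holds for six of the ten thin symplectic groups of degree four, namely those numbered 1--4, 27 and 35 in \cite[Table 4]{BDN}. It also holds for A-1 to A-14 in \cite[Table 1]{BDN}, which are fourteen of the seventeen thin maximally unipotent groups in $\Sp_6$. Our conditions are not necessary: the group of the quintic is thin \cite{BT}, but has $Z(\frac12)=0$.

Let $(f,g)$ be any integral pair of degree $n$ with $f(-1)\ne0\ne g(1)$. The zigzag function of $((x-1)^kf,(x+1)^kg)$ is $Z+k$, and $|Z|\le n$. By (Z2), the group of this pair is thin for every $k\ge2n+2$.

\subsubsection{Calabi--Yau complete intersections}

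Consider a Calabi--Yau complete intersection of degrees $d_1,\dots,d_r\ge2$ in projective space. It has dimension $n-1$, where $n:=\sum(d_i-1)$. Mirror symmetry attaches to it the pair
\[f=(x-1)^n,\qquad g=\prod_{i=1}^r\frac{x^{d_i}-1}{x-1}.\]

\begin{corollary}
Suppose that $n\ge4$. The group of this pair is thin if $r\ge2$ and all the $d_i$ are even. It is also thin if exactly $s$ of the $d_i$ exceed $2$ and at least $2s+2$ of them equal $2$.
\end{corollary}

\begin{proof}
We have $G_{f,g}=\prod_i(1-x^{d_i})/(1-x)^{d_i}$. In the first case this is $\prod_iF_{d_i}^*$, and $Z\ge r$. Apply Theorem \ref{thm: families}(2), Theorem \ref{thm: product} and Proposition \ref{prop: thin}.

In the second case, each quadric contributes the constant $1$ to $Z$, and each other factor contributes $d_i(1-2\theta)-\psi(d_i\theta)$. So (Z2) holds with $\Delta=s$, $b=r-s$ and $a=b+\sum_{d_i>2}d_i$.
\end{proof}

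\subsubsection{Sharpness of (Z1)}

By parity, the first value of $\max Z$ that (Z1) excludes is $3\min Z+2$.

\begin{proposition}\label{prop: sharp}
For every $m\ge2$, there is a hypergeometric pair with $\min Z=m$ and $\max Z=3m+2$ whose group is not the free product of $\langle A\rangle$ and $\langle T\rangle$.
\end{proposition}

\begin{proof}
For $0<\vartheta<\pi/2$, let
\[f=(x-1)^m(x^2-2x\cos\vartheta+1)^{m+1},\qquad g=(x+1)^m(x^2+1)^{m+1}.\]
The values of $Z$ are $m$ and $3m+2$, and $A$ has infinite order because $f$ has a repeated root. The poles of $G_{f,g}$ of highest order are $e^{\pm i\vartheta}$. So as $k\to\infty$,
\[c_k=k^m\operatorname{Re}\big(C(\vartheta)e^{ik\vartheta}\big)+O(k^{m-1})\]
locally uniformly in $\vartheta$, where $C$ is continuous and nowhere zero. For large $k$, the continuous function $\vartheta\mapsto c_k$ therefore changes sign, and so it vanishes at some $\vartheta$.

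Since $G_{f,g}(1/x)=\pm G_{f,g}(x)$, the expansions \eqref{eqn: expansions} give $c_{-k}=0$ for this $\vartheta$ as well. Thus $T=1-u\otimes t$ commutes with $A^kTA^{-k}=1-A^ku\otimes(t\circ A^{-k})$. This does not happen in $\langle A\rangle*\langle T\rangle$.
\end{proof}

\end{document}
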